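\documentclass[leqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand\PA{\mathit{PA}^-}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\cO{\mathcal O}
\newcommand\Grow{\mathrm{Big}}
\newcommand\Pow{\mathrm{Pow}}
\newcommand\Cert{\mathrm{Cert}}
\newcommand\Gap{\mathrm{Gap}}
\newcommand\ep{\varepsilon}
\newcommand\bd{\preccurlyeq}
\newcommand\db{\sqsubseteq}

\title{Diophantine representations without induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Every recursive function is represented by a Diophantine formula in the
universal theory $\PA$ of discretely ordered semirings, and any two
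disjoint r.e.\ sets are separated there by such a formula. Hence
Hilbert's tenth problem is unsolvable for each consistent extension of
$\PA$, and over each discretely ordered ring.
\end{abstract}

By the Matiyasevich--Robinson--Davis--Putnam (MRDP) theorem~\cite{mat},
every r.e.\ set is Diophantine. To combine this with the G\"odel--Rosser
argument, one needs a theory that can \emph{refute} enough Diophantine
equations, and the known refutations use induction. Gaifman and
Dimitracopoulos~\cite{gd} formalized the MRDP theorem in
$I\Delta_0+\mathit{EXP}$. For a consistent extension $T$ of this theory,
it is therefore undecidable whether an equation is solvable in a model
of~$T$. Kaye~\cite{kaye:dio,kaye:h10} obtained the same conclusion for
extensions of $IU_1^-$, the theory of parameter-free bounded universal
induction. The case of open induction goes back to
Shepherdson~\cite{shep}, with partial results in \cite{wil,vdd,otero}.
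Je\v r\'abek~\cite{jer:div} proved the problem decidable for Robinson's
$Q$, and asked about $\PA$ \cite[Problem~4.3]{jer:div}. He had shown
earlier~\cite{jer:seq} that $\PA$ can code sequences, even without the
subtraction axiom.

We prove that this subtraction-free $\PA$ already has Diophantine
versions of the classical representation theorems. For any disjoint
r.e.\ sets $A,B$, there is one equation $p(x,\vec y)=q(x,\vec y)$ which
is solvable in $\N$ exactly for $x\in A$, and which $\PA$ refutes for
each $x\in B$ (Theorem~\ref{thm:sep}). Every recursive function is
represented in $\PA$ by a Diophantine formula (Theorem~\ref{thm:rep}).
Thus Kaye's undecidability theorem holds for \emph{all} consistent
extensions of $\PA$. The questions of Shepherdson and Je\v r\'abek are
two instances. Others are complete theories, so that no discretely
ordered ring has a decidable existential theory.

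The proof works with the logarithms of nonstandard numbers to a fixed
nonstandard base, viewed as reals. A lattice can be certified to have no
short vector by finitely many equations, in the spirit of the
transference theorems of the geometry of numbers. We use such
certificates to force a logarithm into a Cantor set, and then simulate
computations by polynomial equations over that set. The lattices come
from the systems of isometries associated with the Rauzy gasket
\cite{ar,lev,ahs}; their discrete version, and the reduction step we
use, also appear in the Fine--Wilf theorem for three periods~\cite{cmr}.
Computing with sums of sets of integers is an idea known from Je\.z and
Okhotin~\cite{jo}. Finally, heights on an elliptic curve let us pass the
input to the computation as a parameter of one fixed equation.

\begin{Def}\label{def:pa}
As in~\cite{jer:seq}, $\PA$ is the theory in the language
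$\langle0,1,+,\cdot,\le\rangle$ stating that $+$ and $\cdot$ are
commutative and associative with neutral elements $0$ and $1$, that
$\cdot$ distributes over $+$, that $\le$ is total and transitive, and
\[x+1\nleq x,\qquad x\le y\to(x=y\lor x+1\le y),\qquad
x\le y\to(x+z\le y+z\land xz\le yz).\]
A \emph{Diophantine formula} has the form $\exists\vec y\,(p=q)$, where
$p,q$ are terms.
\end{Def}

By \cite[Lemmas 2 and 4]{jer:seq}, a model $M\vDash\PA$ is linearly
ordered with initial segment $\N$, it satisfies the cancellation laws,
and $(x+y)^2+x$ is injective on $M^2$. The last fact makes Diophantine
formulas closed under conjunction in $\PA$. Inside a Diophantine
formula, $p\le q$ always stands for $\exists z\,(p+z=q)$.

Let $D$ be the ring of differences of $M$. Its additive group is
linearly ordered with least positive element $1$, and multiplication by
a nonzero element of $M$ is strictly increasing. We cannot assume the
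same for other positive elements of~$D$. Let $K$ be the localization of
$D$ at $M\smallsetminus\{0\}$, ordered by the sign of the numerator, and
let $P\subseteq K$ consist of the fractions $m/n$ with
$m,n\in M\smallsetminus\{0\}$. Then $P$ is an ordered multiplicative
group, closed under $+$, which acts on $K$ by increasing maps. In
Diophantine formulas we allow variables over $D$ and over the formal
extension $D[\sqrt2]$, as abbreviations for tuples of ordinary
variables.

We begin with two ways of comparing a number with a power of another.
The first uses the familiar congruence for Pell sequences~\cite{mat}.

\begin{Lem}\label{lem:big}
There is a Diophantine formula $\Grow(w,h,t)$ which holds in $\N$
whenever $t\ge(h+w+3)^w$, and which implies in every model of $\PA$ that
$t\ge h^k$ for all standard $k\le w$.
\end{Lem}
\begin{proof}
Put $b=h+w+1$ and $a=b+2$, and let $\Grow$ be
\[\exists x,y,q\,(x^2+y^2=axy+1\land y\le x\le t\land y=w+bq).\]
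Let $\psi_0=0$, $\psi_1=1$, $\psi_{k+1}=a\psi_k-\psi_{k-1}$. As
$\psi_{k+1}-\psi_k=\psi_k-\psi_{k-1}+b\psi_k$, each $\psi_k$ belongs to
$\N[b]$ and has constant term~$k$. In $\N$, take $y=\psi_w$ and
$x=\psi_{w+1}\le a^w$.

In any model, define $y_k\in D$ by $y_0=x$, $y_1=y$,
$y_{k+1}=ay_k-y_{k-1}$. Then $x>0$, and for standard $k\ge1$,
\[xy_{k+1}=yy_k-\psi_k,\qquad y=\psi_ky_k-\psi_{k-1}y_{k+1}.\]
We claim that $y_k>0$ for $1\le k\le w$. We have $y_1\ge w$. If $k<w$ and
$y_k>0\ge y_{k+1}$, the two identities give $\psi_k\ge y\ge\psi_k$. So
$b$ divides $w-k$ in $D$, contrary to $0<w-k<b$.

Now let $1\le k\le w$. Since $x-y\in M$, we get
$xy_{k+1}\le yy_k\le xy_k$. Hence $y_{k+1}\le y_k$, and
$y_{k-1}\ge(b+1)y_k\ge hy_k$. It follows that $t\ge y_0\ge h^k$.
\end{proof}

\begin{Lem}\label{lem:pow}
There are a Diophantine formula $\Pow(\vec c,u,t)$ and a recursive
sequence of tuples $\vec c_\nu$ of natural numbers, $\nu\ge2$, such that:
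\begin{enumerate}
\item $\N\vDash\Pow(\vec c_\nu,u,u^\nu)$ for all sufficiently large $u$.
\item In every model of $\PA$, $\Pow(\vec c_\nu,u,t)$ implies
$u^{\nu-1}\le t\le ku^{\nu+1}$ for some $k\in\N$.
\end{enumerate}
\end{Lem}
\begin{proof}
Fix a Weierstrass cubic $E\subseteq\mathbb P^2_\Q$ with a point
$\pi\in E(\Q)$ of infinite order, for example $(0,0)$ on $y^2+y=x^3-x$.
Write $\mathrm{tr}_\pi$ for translation by~$\pi$. We need two standard
facts~\cite{hs}. By the theorem of the square, there is an isomorphism
\[\chi\colon\mathrm{tr}_{(\nu+1)\pi}^*\cO_E(1)\otimes\cO_E(\nu)
\longrightarrow\mathrm{tr}_\pi^*\cO_E(\nu+1).\]
By the N\'eron--Tate theorem, the largest absolute value $H_m$ of the
coprime integer coordinates of $m\pi$ satisfies
$\log H_m=\kappa m^2+O(1)$, where $\kappa>0$.

Let $\mathrm{Add}$ be a finite set of trihomogeneous equations over $\Z$
defining the graph of addition as a closed subscheme of
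$(\mathbb P^2_\Q)^3$, and let $p\in\Z^3$ represent~$\pi$. The tuple
$\vec c$ consists of a number $c$ and a triple $q\in D^3$. In
$\vec c_\nu$, we take $c=\nu-1$, and $q\in\Z^3$ representing
$(\nu+1)\pi$. The formula $\Pow$ says that $\Grow(c,u,t)$, and that there
are $x,z\in D^3$, $y',y''\in M^3$, $m_1,m_2\in M$, and linear forms
$\lambda,\mu$ with coefficients in $\{0,\pm1\}$, such that each of the
triples $x$, $y=y'-y''$, $z$ generates the unit ideal, and
\begin{gather*}
\mathrm{Add}(x,p,y),\qquad\mathrm{Add}(x,q,z),\qquad
m_1=\lambda(x),\qquad m_2=\mu(z),\\
1\le m_1,\qquad\textstyle\sum_i(y'_i+y''_i)\le um_1,\qquad tm_1\le m_2.
\end{gather*}

(i): Let $x,y,z$ be coprime coordinates of $m\pi$, $(m+1)\pi$,
$(m+\nu+1)\pi$. It suffices to have $3H_{m+1}/H_m\le u$ and
$u^\nu\le H_{m+\nu+1}/H_m$. For large $u$, the first inequality holds for
some $m$ with $2\kappa m=\log u+O(1)$. Then
$\log(H_{m+\nu+1}/H_m)=(\nu+1)\log u+O_\nu(1)$, which gives the second.
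Also $\Grow(\nu-1,u,u^\nu)$ holds for large~$u$.

(ii): The lower bound comes from Lemma~\ref{lem:big}. The triples
$x,y,z$ define points of $E$ over the ring $D\otimes\Q$, together with
trivializations of the pullbacks of $\cO_E(1)$. As points, $y=x+\pi$ and
$z=x+(\nu+1)\pi$. Thus the pullback of $\chi$ along $x$ is
multiplication by a unit $\ep$ of $D\otimes\Q$. Every section of
$\cO_E(\nu+1)$ is given by a form, so $\chi$ maps
$\mathrm{tr}_{(\nu+1)\pi}^*\mu\otimes\lambda^\nu$ to $\mathrm{tr}_\pi^*G$
for some form $G$ over $\Q$ of degree $\nu+1$. Consequently,
$\ep m_2m_1^\nu=G(y)$. Since $D$ is discrete and $\ep\ne0$, we have
$|\ep|\ge1/k_1$ for a standard $k_1$. Expanding $G(y'-y'')$ gives
$|G(y)|\le k_2(um_1)^{\nu+1}$ for a standard $k_2$. Hence
$tm_1^{\nu+1}\le m_2m_1^\nu\le k_1k_2(um_1)^{\nu+1}$, and we cancel
$m_1^{\nu+1}$.
\end{proof}

Next we need to estimate elements of $D[\sqrt2]$. The following
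substitute for the $O$-notation is multiplicative even if $D$ is not an
ordered ring.

\begin{Def}\label{def:frame}
For $a\in K$ and $p\in P$, write $a\bd p$ if $a=q-q'$, where $q,q'\in P$
and $q+q'\le kp$ for some $k\in\N$. This implies $|a|\le kp$. We have
$p\bd p$, and
\begin{equation}\label{eq:rules}
a,b\bd p\implies a\pm b\bd p,\qquad a\bd p,\ b\bd q\implies ab\bd pq.
\end{equation}

A \emph{frame} is a model $M\vDash\PA$ with elements $w,h,t,t',X,Y$ such
that $w$ is nonstandard, $h\ge2$, $w+t\le t'$, $X^2=2Y^2+1$, and for all
$k\in\N$, $h^k\le t$ and $t'^k\le Y$. The elements bounded by standard
powers of $t'$ form a submodel $M_0$, and a formula \emph{holds in the
frame} if it holds in~$M_0$. Let $D_0$ and $P_0$ be the differences and
fractions of $M_0$, and let $S=D_0[\sqrt2]$, with conjugation
$s\mapsto\bar s$. For $s=a+b\sqrt2\in S$ and $p\in P_0$, let $s\bd p$
mean $a+bX/Y\bd p$. Put
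\[\deg p=\inf\{i/j:i,j\in\Z,\ j>0,\ p^j\le t^i\}\in[-\infty,\infty].\]
The degree is monotone, it takes products to sums where it is finite,
and it vanishes on $h$ and on standard numbers.

A \emph{unit} will mean an element $(x+y\sqrt2)(x'-y'\sqrt2)$, where
$x,y,x',y'$ are elements of the model with $x^2=2y^2+1$ and
$x'^2=2y'^2+1$. Units form a group, in which the inverse is the
conjugate. For nonzero $m,n$, let $s\db m/n$ be the Diophantine formula
saying that for some $x,y,a,a',b,b'$,
\[x^2=2y^2+1,\qquad s=(x-y\sqrt2)\bigl(a-a'+(b-b')\sqrt2\bigr),\qquad
(a+a'+b+b')n\le4mx.\]
\end{Def}

\begin{Lem}\label{lem:frame}
In $\N$, the units are the integer powers of $3+2\sqrt2$, and $s\db m/n$
holds whenever $|s|\le m/n$. In any frame:
\begin{enumerate}
\item The rules \eqref{eq:rules} hold in $S$, and $s\db m/n$ implies
$s\bd m/n$.
\item If $s,\bar s\bd1/w$, then $s=0$.
\item Let $U$ be the group of units $\omega$ with $\omega^{\pm1}\bd t^k$
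for some $k\in\N$. There is a homomorphism $\deg\colon U\to\R$ such that
$\omega\bd p$ implies $\deg\omega\le\deg p$, and $\deg\omega<0$ implies
$\omega\bd1$. A nonempty sum of elements of $U$ of distinct degrees is
nonzero.
\end{enumerate}
\end{Lem}
\begin{proof}
In $\N$, write $x+y\sqrt2=(3+2\sqrt2)^k$ and $s'=s(x+y\sqrt2)$. For large
$k$ we have $|\bar s'|\le|s'|$. Both coordinates of $s'$ are then at most
$|s'|\le2x|s|$ in absolute value, as required.

(i): The map $a+b\sqrt2\mapsto a+bX/Y$ is additive. It is multiplicative
up to an error $bb'/Y^2$ with $b,b'\in D_0$, which is ${\bd}\,p$ for all
$p\in P_0$. This gives \eqref{eq:rules}. Note that $1\le X/Y\le2$. If
$x^2=2y^2+1$ in $M_0$, then $x+y\sqrt2\bd x$. Also $x-y\sqrt2\bd1/x$,
because $(x-yX/Y)(x+yX/Y)=1-y^2/Y^2\bd1$. The claim about $\db$ follows.

(ii): Adding and subtracting, we get $a,b\bd1/w$ for $s=a+b\sqrt2$. As $w$
is nonstandard, $|a|,|b|<1$.

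(iii): For $\omega=(x+y\sqrt2)(x'-y'\sqrt2)$ and $q=x/x'$, we have just
seen that $\omega\bd q$ and $\omega^{-1}\bd q^{-1}$. If $q$ is any
fraction with these two properties and $\omega\bd p$, then $1\bd p/q$,
so $q\le kp$ for a standard~$k$. Thus $\deg\omega:=\deg q$ is well
defined, it is a homomorphism on $U$ by \eqref{eq:rules}, and it has the
two stated properties. If a sum of units of distinct degrees vanished,
division by the term of highest degree would give $1\bd p$ with
$\deg p<0$, which is impossible.
\end{proof}

For units $\gamma,\gamma'$, let $f\in[\gamma,\gamma']$ mean that
$\overline{f/\gamma}\bd1$ and $f/\gamma'\bd1$. One should think of a
Laurent polynomial whose monomials lie between $\gamma$ and $\gamma'$.
Indeed, if $\gamma,\gamma'\in U$, then $[\gamma,\gamma']$ contains every
signed sum of elements of $U$ with degrees strictly between
$\deg\gamma$ and $\deg\gamma'$. The next lemma replaces a universal
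statement about such elements by a Diophantine one.

\begin{Lem}\label{lem:cert}
For each $k,n$, there is a Diophantine formula
$\Cert(F,\vec\gamma,\vec\gamma',w)$, where $F$ is a $k\times n$ matrix
over $D[\sqrt2]$ and $\gamma_j,\gamma'_j$ $(j\le n)$ are units, such that:
\begin{enumerate}
\item If $\Cert$ holds in a frame, then $Ff=0$ has no nonzero solution
$f\in S^n$ with $f_j\in[\gamma_j,\gamma'_j]$ for all~$j$.
\item Let $F$ be a matrix over $\Z[T^{\pm1}]$, and $e_j,e'_j\in\Z$.
Assume that $Ff=0$ has no nonzero solution $f\in\Q[T^{\pm1}]^n$ in which
all exponents of $f_j$ lie in $[e_j-1,e'_j]$. Then for every $w\ge1$ and
all sufficiently large units $d$,
$\N\vDash\Cert(F(d),(d^{e_j})_j,(d^{e'_j})_j,w)$.
\end{enumerate}
\end{Lem}
\begin{proof}
The formula says that there are $m\ge1$ and matrices
$Z,Y_0,Y_1,Y_2,Y_3$ over $D[\sqrt2]$, with $Z$ of size $n\times n$, such
that for all $i,j$,
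\[mI=Y_0F+Y_3Z,\qquad(mZ-Y_1F)_{ij}\gamma'_j\db m/w,\qquad
\overline{(mZ-Y_2F)_{ij}\gamma_j}\db m/w.\]

(i): For a solution $f$, we have $mZf=(mZ-Y_1F)f=(mZ-Y_2F)f$. So the
entries of $Zf$ and their conjugates are ${\bd}\,1/w$. By
Lemma~\ref{lem:frame}, $Zf=0$, whence $mf=0$ and $f=0$.

(ii): On $\mathbb P^1_\Q$, let
$\mathcal E=\bigoplus_j\cO\bigl((e'_j+1)[\infty]-(e_j-1)[0]\bigr)$, and let
$\mathcal V\subseteq\mathcal E$ be the sheaf of sections killed by~$F$.
The assumption says that $\mathcal V(-[\infty])$ has no nonzero global
section. Every vector bundle on $\mathbb P^1_\Q$ is a direct sum of line
bundles (the Birkhoff--Grothendieck theorem, see~\cite{hm}). The summands
of $\mathcal V$ thus have degrees $\le0$, so there is an injective
morphism $\iota\colon\mathcal V\to\cO^n$.

The quotient $\mathcal E/\mathcal V$ is torsion-free. Hence $\mathcal V$
is a direct summand of $\mathcal E$ over each of the principal ideal
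domains $\Q[T^{\pm1}]$, $\cO_\infty$, $\cO_0$, and $\iota$ extends to
$\mathcal E$ over each of them. The three extensions are matrices
$Z,W_1,W_2$ over $\Q(T)$. After scaling $\iota$, the entries of $Z$ are in
$\Z[T^{\pm1}]$. The functions $(W_1)_{ij}T^{e'_j+1}$ are regular at
$\infty$, and $(W_2)_{ij}T^{e_j-1}$ are regular at~$0$. The three matrices
agree on $\ker F$, and are injective on it. So there are matrices $Y'_i$
over $\Q(T)$ with
\[I=Y'_0F+Y'_3Z,\qquad Z-Y'_1F=W_1,\qquad Z-Y'_2F=W_2.\]
Substitute $T=d$, let $m$ be a common denominator of the $Y'_i(d)$, and
put $Y_i=mY'_i(d)$. Conjugation replaces $d$ by $1/d$, so both
expressions to be bounded have absolute value $m\cdot O(1/d)$. This is at
most $m/w$ for large~$d$.
\end{proof}

We will apply this to linear systems expressing that a function is
constant along the edges of the following graphs.

\begin{Def}\label{def:graph}
For $a\in\R^3_{\ge0}$, put $L=a_1+a_2+a_3$ and $\ell_i=L-a_i$. The
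multigraph $G(a)$ has vertex set $[0,L]$, and for each $i\le3$ and
$y\in[0,a_i]$, an edge $(i,y)$ joining $y$ to $y+\ell_i$. If $a\in\N^3$,
then $G_0(a)$ is the subgraph on the vertices from $\Z+\frac12$.

A pair $(a,y)$ is \emph{bad} if $a\in\R^3_{>0}$, $0\le y\le a_1$, and
$G(a)$ with the edge $(1,y)$ deleted has a component which is a finite
tree, avoids $0$, $L$, and at least one end of this edge, and meets the
additive group generated by $y$ and the $a_i/2$. Badness is invariant
under positive scaling.

Let $\alpha\in(0,1)$ satisfy $\alpha+\alpha^2+\alpha^3=1$, and put
$\rho=(\alpha,\alpha^2,\alpha^3)$. The map
$J(a)=(a_1+a_2+a_3,a_1,a_2)$ is in $\mathrm{GL}_3(\Z)$, and
$J\rho=\rho/\alpha$. Its other two eigenvalues are nonreal, of modulus
$\sqrt\alpha$. Let $\Delta\subseteq\R^3_{>0}$ be the open cone where all
$a_i<L/2$. Put $b=\alpha-\alpha^2=\alpha^3+\alpha^4$, and
\[f_0(y)=\alpha^3y,\qquad f_1(y)=\alpha^4y+b.\]
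Let $\Lambda$ be the least closed set which contains $0$ and is mapped
into itself by $f_0$ and $f_1$. Let $H$ be the least set which contains
the interval $(\alpha^4,b)$ and is mapped into itself by $f_0$ and $f_1$.
\end{Def}

\begin{Lem}\label{lem:graph}
\leavevmode
\begin{enumerate}
\item If $a\in J^n\Delta$ for some $n\ge0$, then $(a,0)$ is bad.
\item If $y\in H$, then $(\rho,y)$ is bad.
\item If $\lambda\in\Lambda$, there are $a\in\N^3$ with $L$ arbitrarily
large, and edges $(1,y)$ of $G_0(a)$, such that $(a,y)/L$ is arbitrarily
close to $(\rho,\lambda)$, and $G_0(a)$ without $(1,y)$ is connected.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $a=Ja'$, where $a'$ is positive with sum $L'=a_1$. The edges $(1,y)$ of
$G(a)$ with $y>a'_3$ are pairwise disjoint, and they join each
$z\in(L',L]$ to $z-\ell_1\le L'$. Contract them, identifying $z$ with
$z-\ell_1$. The right ends of all edges $(2,y)$ and $(3,y)$ move, and the
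result is $G(a')$: the edges $(2,y)$, $(3,y)$, and the remaining $(1,y)$
become $(1,y)$, $(2,y)$, and $(3,y)$, respectively. The vertices $0,L$ go
to $0,L'$. The same contraction takes $G_0(a)$ to $G_0(a')$ if
$a'\in\N^3$ and $a'_1>0$. The preimage of a finite tree is a finite tree,
and that of a connected graph is connected.

(i): If $a'\in\Delta$, then $L'/2$ is an isolated vertex of $G(a')$. For
$a=J^na'$, the component of $L'/2$ in $G(a)$ is therefore a finite tree
avoiding $0$ and~$L$. It does not meet the edge $(1,0)$, and $L'/2$ is an
integer combination of the $a_i/2$.

For the other two parts, call an edge \emph{pendant} if its deletion
leaves a component which is a finite tree, avoids $0$ and $L$, and
contains exactly one end of the edge. We claim that being pendant in $G$,
and lying on a cycle in $G_0$, both pass
\begin{equation}\label{eq:pass}
\begin{aligned}
&\text{from $(1,y)$ for $c$ to $(1,y)$ for $J^3c$,}\\
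&\text{from $(1,y)$ for $c$ to $(1,y+a_1-a_2)$ for $a=J^4c$.}
\end{aligned}
\end{equation}
Both properties lift through the contractions. This gives the first line,
and it shows that $(2,y)$ has the property for $a=J^4c$. Let
$z=y+\ell_2$ be the right end of this edge. Since $y\le c_1<a_2-a_3$, we
have $\max_ia_i<z<\ell_3<L$. Thus the only edges at $z$ are $(2,y)$ and
$(1,y+a_1-a_2)$. A cycle through one of them passes through the other. A
finite tree cut off by one of them becomes a tree cut off by the other
when we add or remove~$z$. This proves \eqref{eq:pass}.

(ii): Let $a=\rho$. If $y\in(\alpha^4,b)$, then $y+\ell_1\in(a_1,\ell_2)$ is
a leaf, so $(1,y)$ is pendant. By \eqref{eq:pass} for $c=\alpha^3\rho$ and
$c=\alpha^4\rho$, the set of $y$ such that $(1,y)$ is pendant is mapped
into itself by $f_0$ and $f_1$. So it includes~$H$.

(iii): Let $a^n=J^n(1,0,0)$, with sum $L_n$. Then $a^n/L_n\to\rho$ and
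$L_n/L_{n+1}\to\alpha$. The graph $G_0(a^0)$ is one vertex with a loop, so
all $G_0(a^n)$ are connected. Let $\Lambda'$ consist of all limits of
$y_n/L_n$ along sequences of $n\to\infty$, where $(1,y_n)$ lies on a cycle
of $G_0(a^n)$. This set is closed. By \eqref{eq:pass}, it contains $0$ and
is mapped into itself by $f_0$ and $f_1$. Hence
$\Lambda\subseteq\Lambda'$.
\end{proof}

\begin{Def}\label{def:system}
A \emph{system} is a finite list of conditions on real variables. Each is
a nonstrict linear inequality with integer coefficients (a constant term
is allowed), or an expression $\Gap(a,y)$, where $a$ is a triple of
variables and $y$ is a variable. An assignment satisfying the
inequalities is a \emph{strong solution} if for each $\Gap(a,y)$ there is
$s>0$ with $a=s\rho$ and $y\in s\Lambda$. It is a \emph{weak solution} if
for each $\Gap(a,y)$, the pair $(a,y)$ is not bad.
\end{Def}

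\begin{Lem}\label{lem:compile}
Given a system with a distinguished variable $\delta$, and $N\in\N$, we
can compute a Diophantine formula $\Phi(w,h,t,u)$ such that:
\begin{enumerate}
\item Suppose there is a strong solution with values in $(-N,N)$ and with
$\delta=1/\nu$, $\nu\in\N$. Let $w\ge1$ and $\ep>0$. Then
$\N\vDash\Phi(w,h,t,u)$ whenever $u$ is sufficiently large, $t=u^\nu$, and
$h\ge t^\ep$.
\item If $\Phi(w,h,t,u)$ holds in a frame and $u\ne0$, there is a weak
solution with $\delta=\deg u$.
\end{enumerate}
\end{Lem}
\begin{proof}
The formula asserts that there is a unit $\omega_\xi$ for each variable
$\xi$, with $\omega_\xi^{\pm1}\db t^N$, $\omega_\delta\db hu$, and
$\omega_\delta^{-1}\db h/u$. For each inequality $\sum k_\xi\xi\le k$, it
demands $\prod\omega_\xi^{k_\xi}\db ht^k$.

For each $\Gap(a,y)$, it demands units $r_1,r_2,r_3,x_0,d$ such that
\begin{equation}\label{eq:close}
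(r_i^2/\omega_{a_i})^{\pm1}\db h,\qquad(x_0/\omega_y)^{\pm1}\db h,\qquad
d^{\pm1}\db h,
\end{equation}
and two certificates. Put $v=(r_1r_2r_3)^2$, $v_i=v/r_i^2$, and
$x_1=x_0v_1$. For both $e=0$ and $e=1$, we require $\Cert$ for the
equations
\begin{equation}\label{eq:lin}
(1-v_1)(g+g')=b_1+c_1+k,\qquad(1-v_i)(g+g')=b_i+c_i\quad(i=2,3),
\end{equation}
in nine unknowns with the ranges
\begin{equation}\label{eq:range}
\begin{gathered}
g\in[d,x_e/d^2],\qquad g'\in[x_ed^2,v/d],\qquad k\in[x_1,x_1],\\
b_i\in[d,v_i/d],\qquad c_i\in[vd,vv_i/d].
\end{gathered}
\end{equation}

(i): Choose $\omega_\xi$ within a constant factor of $t^\xi$. For large
$u$, only the conditions for $\Gap(a,y)$ need an argument. Let
$(a,y)=s(\rho,\lambda)$. Take $(a^*,y^*)$ from
Lemma~\ref{lem:graph}(iii), with associated $L,\ell_i$, so that
$s/L<\ep/2$ and $s(a^*,y^*)/L$ is within $\ep/2$ of $(a,y)$. Choose a unit
$d$ within a constant factor of $t^{s/(2L)}$, and put $r_i=d^{a^*_i}$ and
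$x_0=d^{2y^*}$. Then \eqref{eq:close} holds for large~$u$.

It remains to check the assumption of Lemma~\ref{lem:cert}(ii), with
$v_i=T^{2\ell_i}$. Put $y_e=y^*+e\ell_1$. The exponents allowed for
$g,g',k,b_i,c_i$ are, respectively,
\[[0,2y_e-2],\quad[2y_e+1,2L-1],\quad[2y_1-1,2y_1],\quad[0,2\ell_i-1],
\quad[2L,2L+2\ell_i-1].\]
Given a solution, label each vertex $z$ of $G_0(a^*)$ by the pair of
coefficients of $T^{2z-1}$ and $T^{2z}$ in $g+g'$. Compare the
coefficients with exponents in $[2\ell_i,2L-1]$ in \eqref{eq:lin}: the two
ends of every edge other than $(1,y^*)$ have the same label. The vertex
$y_e$ has label $(0,0)$, so $g=g'=0$ by connectedness. Then
$b_i=c_i=k=0$, as the terms on each right-hand side have disjoint ranges
of exponents.

(ii): Assign to $\xi$ the value $\deg\omega_\xi$. By
Lemma~\ref{lem:frame}, the inequalities hold, and $\delta=\deg u$. Suppose
that $(a,y)$ is bad for some condition $\Gap(a,y)$. By \eqref{eq:close},
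the units $d,r_i,v,v_i,x_e$ have degrees $0$, $a_i/2$, $L$, $\ell_i$, and
$y_e=y+e\ell_1$. Let $V$ be the tree witnessing badness, and fix $e$ such
that $y_e\notin V$.

We attach to each $z\in V$ a unit $p_z\in U$ of degree~$z$. If
$y_{1-e}\in V$, we start by attaching $x_{1-e}$ to it. Otherwise we start
at a vertex in the group generated by $y$ and the $a_i/2$. As $V$ is a
tree, we can continue so that $p_{z+\ell_i}=p_zv_i$ along each of its
edges $(i,z)$. With all sums over $z\in V$, put
\[g=\sum_{z<y_e}p_z,\qquad g'=\sum_{z>y_e}p_z,\qquad
b_i=\sum_{z<\ell_i}p_z,\qquad c_i=-\sum_{z>a_i}p_zv_i.\]
Since $V$ is a component, the remaining terms of $(1-v_i)(g+g')$ cancel in
pairs, except for at most one term from the deleted edge. So
\eqref{eq:lin} holds with $k\in\{0,\pm x_1\}$. As $V\subseteq(0,L)$, we also
have \eqref{eq:range}. But $g+g'\ne0$ by Lemma~\ref{lem:frame}(iii), which
contradicts Lemma~\ref{lem:cert}(i).
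\end{proof}

The next two lemmas concern only real numbers. Call a relation on $\R$
\emph{expressible} if there is a system, possibly with auxiliary
variables, such that every weak solution satisfies the relation, and every
tuple in the relation extends to a strong solution. All systems below are
constructed effectively. In each case, a bound on the tuple gives a
computable bound on the auxiliary values that we exhibit.

\begin{Lem}\label{lem:cantor}
Let $j\ge4$, $\tau=\alpha^{3j+12}$, and
$C=\{(1-\tau)\sum_{n\ge0}\ep_n\tau^n:\ep_n\in\{0,1\}\}$. The following are
expressible:
\begin{enumerate}
\item linear equations and nonstrict inequalities over $\Q(\alpha)$,
\item $s\ge1\land x\in sC$,
\item $x,y\in C\land z=xy$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i): Choose eigencoordinates $(s,z)\in\R\times\mathbb C$ for $J$, with
$\rho=(1,0)$. By the Perron--Frobenius theorem, $s>0$ on nonzero
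nonnegative vectors, and we can scale $z$ so that $|z|\le s$ on them. The
map $J$ multiplies $z/s$ by a constant $\kappa$ with $0<|\kappa|<1$. The
algebra $\R[J]$ consists of all maps $(s,z)\mapsto(cs,c'z)$ with $c\in\R$,
$c'\in\mathbb C$. Since $\Delta$ is a nonempty open cone, each point of
the annulus $\{(1,z):|\kappa|\le|z|\le1\}$ is mapped into $\Delta$ by some
element of $\Z[J]$. By compactness, finitely many such elements $X_i$
suffice. We fix them once and for all. Each maps $\rho$ to a positive
multiple of itself.

Consider the conditions $a_1\ge1$, $a_2,a_3\ge0$, and $\Gap(X_ia,0)$ for
all~$i$. Every multiple of $\rho$ with $a_1\ge1$ is a strong solution. Any
other $a$ satisfying the inequalities is a positive multiple of $J^na'$,
where $n\ge0$ and $a'$ is in the annulus. Then $X_ia\in J^n\Delta$ for some
$i$, so $a$ is not a weak solution by Lemma~\ref{lem:graph}(i). We have
thus expressed $x\ge1\land y=\alpha x$. Writing an arbitrary $x$ as a
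difference gives $y=\alpha x$, and (i) follows.

(ii): The set $C$ is the attractor of $d_0(x)=\tau x$ and
$d_1(x)=\tau x+1-\tau$. The compositions $f_0^{j+4}$, $f_1f_0^jf_1^2$, and
$f_1^3f_0^j$ all have slope $\tau$, and map $[0,1]$ into itself. Let
$0,p,p'$ be their fixed points. Then $b\le p,p'\le1$, and
$p\le b+\alpha^{3j+4}$. Multiplication by $p$ conjugates $d_0,d_1$ to the
first and second composition, and multiplication by $p'$ to the first and
third. In particular, $pC,p'C\subseteq\Lambda$.

Take the conditions $s\ge1$, $0\le x\le s$, and $\Gap(s\rho,y)$ for
$y=px,\ p(s-x),\ p'x,\ p'(s-x)$. As $C=1-C$, they hold strongly if
$s\ge1$ and $x\in sC$. For the converse, let $W$ be the set of reals $x$
such that none of $px$, $p(1-x)$, $p'x$, $p'(1-x)$ is in~$H$. By
Lemma~\ref{lem:graph}(ii), it suffices to show $W\cap[0,1]\subseteq C$. We
have $W=1-W$, and $d_i(x)\in W$ implies $x\in W$. So it is enough to see
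that $W$ misses $[\frac12,1-\tau)$.

Let $x$ be in this interval. Then $px\ge b/2>\alpha^4$, so $px\in H$ unless
$px\ge b$. In the latter case, $b\ge\alpha^3$ gives
$x\ge b/p\ge1-\alpha^{3j+1}$. Hence $x=d_1(x')$ with
$-\alpha^{-11}\le x'<0$, and
\[p'x=f_1^3(\alpha^{3j}p'x'),\qquad-1<\alpha^{3j}p'x'<0.\]
Since $f_1$ maps $(-1/\alpha,0)$ onto $(\alpha^4,b)$, we get $p'x\in H$.

(iii): Use the conditions $x,y\in C$, $x+z\in(1+y)C$, and $2x+z\in(2+y)C$.
They hold if $x,y\in C$ and $z=xy$. Conversely, they imply that $C$
contains $x$, $x'=(x+z)/(1+y)$, and $\vartheta x+(1-\vartheta)x'$, where
$\vartheta=1/(2+y)\in[\frac13,\frac12]$. Suppose $x\ne x'$. After
removing common initial digits, we may assume that one of $x,x'$ is in
$[0,\tau]$ and the other in $[1-\tau,1]$. As $\tau<\frac14$, the third
point is then in $(\tau,1-\tau)$, which is disjoint from $C$. So $x=x'$,
that is, $z=xy$.
\end{proof}

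\begin{Lem}\label{lem:machine}
From an index of an r.e.\ set $B$, we can compute a system with a
distinguished variable $\delta$, a number $N$, and an index of a recursive
sequence of integers $\nu_n\ge2$, such that:
\begin{enumerate}
\item If $n\notin B$, there is a strong solution with values in $(-N,N)$
and $\delta=1/\nu_n$.
\item If $n\in B$, there is no weak solution with
$1/(\nu_n+1)\le\delta\le1/(\nu_n-1)$.
\end{enumerate}
\end{Lem}
\begin{proof}
We use machines with a finite control and registers $r_0,\dots,r_k$,
initially zero. In step $t=1,2,\dots$, the machine adds $1$ to the
registers selected by its state; $r_0$ is never selected. Its next state
depends on the current state, on the equalities that now hold between
registers, and on one input bit. The difference of two registers can
serve as a counter, so these machines simulate counter
machines~\cite{min}. We can thus construct one with the following
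property: if the first nonzero input bit arrives in step $n+1$, then it
reaches a designated halting state iff $n\in B$. It stays in that state
once it gets there.

Let $r_i(t)$ be the value of $r_i$ after $t$ steps, so that
$r_i(t)\le t<\frac34\cdot2^t$. For $e\in\{0,1\}$ and $m\ge1$, put
$o_{i,e}(m)=1$ if $m=2^t+r_i(t)$ for some $t\equiv e\pmod2$, $t\ge0$, and
$o_{i,e}(m)=0$ otherwise. Let
\begin{equation}\label{eq:conv}
c_{i,e}(m)=\sum_{l+l'=m}o_{i,e}(l)\,o_{0,e}(l').
\end{equation}
This counts the representations $m=2^t+r_i(t)+2^s$ with
$s\equiv t\equiv e$. Call the interval $[2^t,2^{t+1})$ \emph{phase}~$t$. If
$s=t$, the sum is in phase $t+1$. Otherwise, it is in phase $\max(s,t)$.
Therefore:
\begin{itemize}
\item In a phase $t\not\equiv e$, $t\ge1$, the function $c_{i,e}$ equals
$1$ at $2^t+r_i(t-1)$, and $0$ elsewhere.
\item In a phase $t\equiv e$, we have $c_{i,e}\le2$, and $c_{0,e}$ is even
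by symmetry.
\end{itemize}
In particular, $c_{0,0}(m)+c_{0,1}(m)$ is odd exactly at the beginnings of
the phases $t\ge1$.

It follows that there is a finite automaton which at time $m=1,2,\dots$
reads the numbers $c_{i,e}(m)\in\{0,1,2\}$ and a bit $\iota(m)$, and
outputs the bits $o_{i,e}(m)$ for the run of the machine on the inputs
$\iota(2),\iota(4),\iota(8),\dots$. At time $1$, it outputs $1$ on all
$o_{i,0}$. It detects the beginning of each later phase, and stores the
parity of the phase and the state of the machine. In phase
$t\not\equiv e$, it copies the single $1$ in $c_{i,e}$ to $o_{i,1-e}$, with
a delay of one time unit if step $t$ increments $r_i$. It records which of
these outputs coincide, as well as $\iota(2^t)$. From this it obtains the
new state of the machine when the next phase begins.

Number the states of the automaton, the initial one being $0$. A
\emph{letter} is a tuple $(q,\iota,(c_{i,e})_{i,e})$ consisting of a state
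and values to be read. Let $\Sigma$ be the set of letters. We regard
$q,\iota,c_{i,e}$, the outputs $o_{i,e}$, and the next state $q^+$ as
functions $\Sigma\to\N$. Let $\beta$ bound $|\Sigma|$ and all these
functions, and choose $j\ge4$ in Lemma~\ref{lem:cantor} so that
$10\beta^2\tau<1$. Introduce variables $X_\sigma$ for $\sigma\in\Sigma$,
and write $[f]=\sum_\sigma f(\sigma)X_\sigma$. Our system expresses
\begin{gather}
(1-\tau)X_\sigma\in C,\qquad\textstyle\sum_\sigma X_\sigma=1/(1-\tau),
\label{eq:seq}\\
[q]=\tau[q^+],\qquad[c_{i,e}]=\tau[o_{i,e}][o_{0,e}],\label{eq:run}
\end{gather}
together with $[\iota]/2\le\delta\le2[\iota]$, and $X_\sigma=0$ for all
letters in which the stored state of the machine is halting. This is
possible by Lemma~\ref{lem:cantor}. The variables $X_\sigma$ and $\delta$
are bounded, which gives~$N$.

A sequence $\sigma_1,\sigma_2,\dots$ of letters is coded by the numbers
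$X_\sigma=\sum_{\sigma_m=\sigma}\tau^{m-1}$, so that
$[f]=\sum_mf(\sigma_m)\tau^{m-1}$. Every solution of \eqref{eq:seq} is such
a code, because a nonzero series in $\tau$ with integer coefficients in
$[-\beta,\beta]$ cannot vanish. By \eqref{eq:conv}, the run of the
automaton for any sequence $\iota$ satisfies \eqref{eq:run}.

No other sequence with the same $\iota$ does. Otherwise, let $m$ be the
first place where it differs from the run. For each of our functions $f$,
the two values of $[f]$ are at most $2\beta$, and they differ by at most
$2\beta\tau^{m-1}$. So the right-hand sides in \eqref{eq:run} differ by at
most $8\beta^2\tau^m$. But one of the left-hand sides differs by at least
$\tau^{m-1}-2\beta\tau^m$, which is more.

Finally, let $m=2^{n+1}$ and $\nu_n=\lceil\tau^{1-m}\rceil$. If
$n\notin B$, the run in which $\iota$ is nonzero just at $m$ gives (i). In
a weak solution as in (ii), we would have
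$\tau^{m-1}/4\le[\iota]\le4\tau^{m-1}$, so the first nonzero value of
$\iota$ would be at~$m$. The solution would then code a run that reaches
the halting state, which the system forbids.
\end{proof}

We now return to arithmetic, and put the pieces together.

\begin{Lem}\label{lem:theta}
From an index of an r.e.\ set $B$, we can compute a Diophantine formula
$\theta(\vec c,w)$ and an index of a recursive sequence of tuples
$\vec c(n)$ such that:
\begin{enumerate}
\item If $n\notin B$, then $\N\vDash\theta(\vec c(n),w)$ for all $w\ge1$.
\item If $n\in B$, then in every model of $\PA$, $\theta(\vec c(n),w)$
implies that $w$ is standard.
\end{enumerate}
\end{Lem}
\begin{proof}
Apply Lemma~\ref{lem:compile} to the system from Lemma~\ref{lem:machine},
and put $\vec c(n)=\vec c_{\nu_n}$. Let $\theta$ say that there are
$h,t,u,t',X,Y$ such that
\[2\le h,\quad w+t\le t',\quad X^2=2Y^2+1,\quad\Grow(w,h,t),\quad
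\Grow(w,t',Y),\quad\Pow(\vec c,u,t),\]
and $\Phi(w,h,t,u)$ holds with all its witnesses at most~$t'$.

(i): Take $u$ large, $t=u^{\nu_n}$, and $h=\lceil t^{1/(w+1)}\rceil$. Then
$\Grow(w,h,t)$, $\Pow$, and $\Phi$ hold. Choose $t'$, and then $X,Y$, large
enough.

(ii): If $w$ is nonstandard, we have a frame by Lemma~\ref{lem:big}.
Lemma~\ref{lem:pow} gives $0<u\le t$ and
$1/(\nu_n+1)\le\deg u\le1/(\nu_n-1)$. As $\Phi$ holds in the frame,
Lemma~\ref{lem:compile}(ii) contradicts Lemma~\ref{lem:machine}(ii).
\end{proof}

To use this with $n$ as a parameter, we must define $\vec c(n)$ from $n$ by
a formula that has no false solutions in nonstandard models. The lemma
itself provides one, by means of the recursion theorem.

\begin{Thm}\label{thm:rep}
For every recursive function $f\colon\N\to\N$, there is a Diophantine
formula $\varphi(x,y)$ such that for all $n\in\N$,
\[\PA\vdash\forall y\,\bigl(\varphi(\overline n,y)\leftrightarrow
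y=\overline{f(n)}\bigr).\]
\end{Thm}
\begin{proof}
By the MRDP theorem, the graph of $f$ is defined in $\N$ by
$\exists\vec z\,R(x,y,\vec z)$, where $R$ is an equation. Let $g(n)$ be a
recursive bound on $f(n)$ and on some witness~$\vec z$.

Given an index of an r.e.\ set, take $\theta$ and $\vec c(m)$ from
Lemma~\ref{lem:theta}. The MRDP theorem is effective, so we can compute an
equation $R'$ such that $\exists\vec v\,R'(\vec c,\vec v)$ defines
$\{\vec c(m):m\in\N\}$ in~$\N$. We can then compute a strictly increasing
sequence $k_m$ such that $k_m$ bounds $\vec c(m)$ and some witness
$\vec v$ for it. Put $w_m=1+\max\{g(n):n\le k_{m+1}\}$. The set
\[\{m:\N\vDash\theta(\vec c(m),w_m)\}\]
is r.e.\ uniformly in the index. By the recursion theorem, we can choose
the index so that it is an index of this very set, which we call~$B$. If
$m\notin B$, then Lemma~\ref{lem:theta}(i) gives $m\in B$. Hence $B=\N$.

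Let $\varphi(x,y)$ be
\[\exists\vec c,\vec v,w,\vec z\,\bigl(\vec c,\vec v\le x+\overline{k_0}
\land R'(\vec c,\vec v)\land\theta(\vec c,w)\land y,\vec z\le w
\land R(x,y,\vec z)\bigr).\]
Given $n$, choose $m$ with $k_m\le n+k_0<k_{m+1}$. Then $\vec c(m)$ and
$w_m$ show that $\varphi(n,f(n))$ holds in $\N$, hence in all models
of~$\PA$. Conversely, assume $\varphi(n,y)$ in such a model. Then
$\vec c,\vec v$ are standard, so $\vec c=\vec c(m)$ for some~$m$. By
Lemma~\ref{lem:theta}(ii), $w$ is standard. Thus $y,\vec z$ are standard,
and $y=f(n)$.
\end{proof}

\begin{Thm}\label{thm:sep}
For any disjoint r.e.\ sets $A,B\subseteq\N$, there is a Diophantine
formula $\varphi(x)$ which defines $A$ in $\N$, such that
$\PA\vdash\varphi(\overline n)$ for all $n\in A$, and
$\PA\vdash\neg\varphi(\overline n)$ for all $n\in B$.
\end{Thm}
\begin{proof}
Let $\exists\vec z\,R(x,\vec z)$ define $A$ in $\N$, where $R$ is an
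equation. Take $\theta$ and $\vec c(n)$ for $B$ from
Lemma~\ref{lem:theta}. Theorem~\ref{thm:rep}, applied to each coordinate,
gives a Diophantine formula $\chi(x,\vec c)$ representing
$n\mapsto\vec c(n)$. Let $\varphi(x)$ be
\[\exists\vec z,\vec c\,\Bigl(R(x,\vec z)\land\chi(x,\vec c)\land
\theta\bigl(\vec c,1+\textstyle\sum_iz_i\bigr)\Bigr).\]
Since $A\cap B=\varnothing$, Lemma~\ref{lem:theta}(i) shows that $\varphi$
defines $A$ in $\N$, and true Diophantine sentences are provable
in~$\PA$. Suppose that $n\in B$ and $\varphi(n)$ holds in a model of~$\PA$.
Then $\vec c=\vec c(n)$, so $\vec z$ is standard by
Lemma~\ref{lem:theta}(ii). This gives $n\in A$, a contradiction.
\end{proof}

\begin{Cor}\label{cor:h10}
There is a Diophantine formula $\varphi(x)$ such that for every consistent
theory $T\supseteq\PA$:
\begin{enumerate}
\item It is undecidable whether $T+\varphi(\overline n)$ is consistent.
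\item If $T$ is r.e., then some $\varphi(\overline n)$ is independent
of~$T$.
\end{enumerate}
Moreover, for every discretely ordered commutative ring, it is undecidable
whether a polynomial with integer coefficients has a zero in it.
\end{Cor}
\begin{proof}
Apply Theorem~\ref{thm:sep} to a recursively inseparable pair $A,B$. The
set of $n$ such that $T+\varphi(\overline n)$ is consistent includes $A$
and misses $B$, so it is not recursive. It would be recursive if $T$ were
r.e.\ and decided all $\varphi(\overline n)$. For the last statement,
replace each quantified variable of $\varphi$ by a sum of four squares.
The resulting equation is solvable in $\Z$ for $n\in A$. For $n\in B$ it
has no solution in the ring, as its nonnegative part is a model of~$\PA$.
\end{proof}

Theorem~\ref{thm:sep} fails for $Q$, since Diophantine satisfiability in
models of $Q$ is decidable~\cite{jer:div}. It also fails if we remove from
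$\PA$ the single axiom $x+1\nleq x$. As observed in~\cite{jer:div}, the
remaining axioms hold in $\N\cup\{\infty\}$ with $0\cdot\infty=0$, and
solvability there is easy to decide. An equation between two nonconstant
polynomials is solved by setting all variables to~$\infty$. If one side is
a constant $k$, it suffices to try values up to~$k$.

\begin{thebibliography}{99}

\bibitem{ar}
Pierre Arnoux and G\'erard Rauzy, \emph{Repr\'esentation g\'eom\'etrique de
suites de complexit\'e $2n+1$}, Bulletin de la Soci\'et\'e Math\'ematique de
France 119 (1991), pp.~199--215.

\bibitem{ahs}
Artur Avila, Pascal Hubert, and Alexandra Skripchenko, \emph{On the
Hausdorff dimension of the Rauzy gasket}, arXiv:1311.5361, 2013.

\bibitem{cmr}
M.~Gabriella Castelli, Filippo Mignosi, and Antonio Restivo, \emph{Fine and
Wilf's theorem for three periods and a generalization of Sturmian words},
Theoretical Computer Science 218 (1999), pp.~83--94.

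\bibitem{vdd}
Lou van den Dries, \emph{Which curves over $\mathbf Z$ have points with
coordinates in a discrete ordered ring?}, Transactions of the American
Mathematical Society 264 (1981), pp.~181--189.

\bibitem{gd}
Haim Gaifman and Constantine Dimitracopoulos, \emph{Fragments of Peano's
arithmetic and the MRDP theorem}, in: Logic and algorithmic, Monographies
de L'Enseignement Math\'ematique vol.~30, 1982, pp.~187--206.

\bibitem{hm}
Michiel Hazewinkel and Clyde~F. Martin, \emph{A short elementary proof of
Grothendieck's theorem on algebraic vectorbundles over the projective
line}, Journal of Pure and Applied Algebra 25 (1982), pp.~207--211.

\bibitem{hs}
Marc Hindry and Joseph~H. Silverman, \emph{Diophantine geometry: An
introduction}, Graduate Texts in Mathematics vol.~201, Springer, 2000.

\bibitem{jer:seq}
Emil Je\v r\'abek, \emph{Sequence encoding without induction}, Mathematical
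Logic Quarterly 58 (2012), pp.~244--248.

\bibitem{jer:div}
Emil Je\v r\'abek, \emph{Division by zero}, Archive for Mathematical Logic
55 (2016), pp.~997--1013.

\bibitem{jo}
Artur Je\.z and Alexander Okhotin, \emph{Computational completeness of
equations over sets of natural numbers}, Information and Computation 237
(2014), pp.~56--94.

\bibitem{kaye:dio}
Richard Kaye, \emph{Diophantine induction}, Annals of Pure and Applied
Logic 46 (1990), pp.~1--40.

\bibitem{kaye:h10}
Richard Kaye, \emph{Hilbert's tenth problem for weak theories of
arithmetic}, Annals of Pure and Applied Logic 61 (1993), pp.~63--73.

\bibitem{lev}
Gilbert Levitt, \emph{La dynamique des pseudogroupes de rotations},
Inventiones Mathematicae 113 (1993), pp.~633--670.

\bibitem{mat}
Yuri~V. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem{min}
Marvin~L. Minsky, \emph{Computation: Finite and infinite machines},
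Prentice-Hall, 1967.

\bibitem{otero}
Margarita Otero, \emph{On Diophantine equations solvable in models of open
induction}, Journal of Symbolic Logic 55 (1990), pp.~779--786.

\bibitem{shep}
John~C. Shepherdson, \emph{A nonstandard model for a free variable fragment
of number theory}, Bulletin de l'Acad\'emie Polonaise des Sciences 12
(1964), pp.~79--86.

\bibitem{wil}
Alex~J. Wilkie, \emph{Some results and problems on weak systems of
arithmetic}, in: Logic Colloquium~'77, North-Holland, 1978, pp.~285--296.

\end{thebibliography}
\end{document}
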